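# On the growth of torsion in the cohomology of arithmetic groups of arbitrary ℚ-rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** For arithmetic groups of fundamental rank one and strongly acyclic coefficients, we show that torsion in cohomology grows exponentially in every tower of principal congruence subgroups, whatever the ℚ-rank. The limit formula of Bergeron and Venkatesh holds when the number of primes dividing the level tends to infinity. For $\mathrm{SL}(2,\mathcal O_F)$, where $F$ has one complex place and at least one real place, it holds for all sequences of torsion free subgroups of growing finite index. For $\mathrm{SL}(3,\mathbb Z)$, Bianchi groups and complex cubic fields, the growth occurs in a single degree.

## 1. Introduction

Let $G\subset \mathrm{GL}_m$ be a simply connected, almost $\mathbb Q$-simple algebraic group. Let $K$ be a maximal compact subgroup of $G_\infty=G(\mathbb R)$, with Cartan involution $\vartheta$, and put $\widetilde X=G_\infty/K$. We assume that the fundamental rank $\delta(G)=\operatorname{rank}\mathfrak g_{\mathbb C}-\operatorname{rank}\mathfrak k_{\mathbb C}$ is $1$. Then $n=\dim\widetilde X$ is odd, and we set $q_0=(n+1)/2$.

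Let $\varrho:G\to\mathrm{GL}(V)$ be a nonzero $\mathbb Q$-rational representation, and let $\Lambda\subset V$ be a lattice preserved by a finite index subgroup $\Gamma\subset G(\mathbb Z)$. We call $\Lambda$ *strongly acyclic* if no irreducible constituent $\tau$ of $V_{\mathbb C}$ satisfies $\tau\cong\tau\circ\vartheta$. Let $t^{(2)}_{\widetilde X}(\varrho)$ be the $L^2$-torsion per unit volume. By [BV, Proposition 5.2],
$$c_\varrho:=(-1)^{(n-1)/2}\,t^{(2)}_{\widetilde X}(\varrho)>0 .$$
For $\Gamma'\subset\Gamma$ torsion free of finite index, put
$$v(\Gamma')=\operatorname{vol}(\Gamma'\backslash\widetilde X),\qquad h^q(\Gamma')=\log|H^q(\Gamma';\Lambda)_{\rm tor}|,\qquad h(\Gamma')=\sum_q(-1)^{q-q_0}h^q(\Gamma').$$
For anisotropic $G$, Bergeron and Venkatesh [BV] conjectured that in congruence towers with trivial intersection
$$\lim_{i\to\infty}\frac{h^q(\Gamma_i)}{v(\Gamma_i)}=\begin{cases}c_\varrho,&q=q_0,\\0,&q\ne q_0.\end{cases}\tag{1.1}$$
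For anisotropic $G$ and strongly acyclic $\Lambda$, they proved
$$\lim_{i\to\infty}\frac{h(\Gamma_i)}{v(\Gamma_i)}=c_\varrho .\tag{1.2}$$
The conjecture was extended to isotropic groups in [AGMY].

For isotropic $G$, exponential growth has so far been established only in $\mathbb Q$-rank one. For Bianchi groups there are lower bounds by Pfaff [Pf] and upper bounds by Raimbault [Ra1]. Hyperbolic manifolds are treated in [MR1].

Müller and Rochon [MR2, Theorem 1.3] consider principal congruence subgroups of $\mathrm{SL}(2,\mathcal O_F)$, where $F$ has $r_2=1$ complex place and $r_1>1$ real places. They bound the torsion in the degrees $q\equiv q_0 \pmod 2$ from below. If the rational cohomology vanishes, their proof gives (1.2). Otherwise they assume $\Lambda$ self-dual and obtain half the constant. Berland [Be] added error terms in acyclic cases.

In higher $\mathbb Q$-rank, Matz and Müller [MzM] determined the asymptotics of a regularized analytic torsion, but no Cheeger–Müller theorem is available for it. We avoid the need for one. Let $\Gamma(N)$ be the principal congruence subgroup of level $N$ in $G(\mathbb Z)$, and let $\nu(N)$ be the number of primes dividing $N$.

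**Theorem 1.1.** *Let $G$ be $\mathbb Q$-isotropic with $\delta(G)=1$, and let $\Lambda$ be a strongly acyclic $G(\mathbb Z)$-lattice.*

1. *There are $C>0$ and $0<\eta<1$ such that for every $k$,*
$$\limsup_{N\to\infty,\ \nu(N)\ge k}\left|\frac{h(\Gamma(N))}{v(\Gamma(N))}-c_\varrho\right|\le C\eta^k .$$
*In particular, (1.2) holds for $\Gamma_i=\Gamma(N_i)$ whenever $\nu(N_i)\to\infty$.*
2. *For every tower $N_1\mid N_2\mid\cdots$ with $N_i\to\infty$,*
$$\liminf_{i\to\infty}\ \sum_q\frac{h^q(\Gamma(N_i))}{v(\Gamma(N_i))}>0 .$$

This applies, for instance, to $\mathrm{SL}(3,\mathbb Z)$, $\mathrm{SL}(4,\mathbb Z)$ and isotropic spin groups of signature $(p,q)$ with $pq$ odd and $p+q\ge6$. The condition $\nu(N_i)\to\infty$ holds along a set of levels of density one, and in every tower that is cofinal among congruence subgroups. For the groups of [MR2], no condition on the subgroups is needed beyond torsion freeness.

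**Theorem 1.2.** *Let $F$ be a number field with $r_2=1$ and $r_1\ge1$. Let $\Gamma\subset\mathrm{SL}(2,\mathcal O_F)$ have finite index, and let $\Lambda$ be a strongly acyclic $\Gamma$-lattice. Let $\Gamma_i\subset\Gamma$ be any torsion free subgroups of finite index tending to infinity. Then $H^*(\Gamma_i;\Lambda)$ is finite and (1.2) holds. If $r_1=1$, then (1.1) holds in every degree. If $r_1=2$, then $\liminf h^{q_0}(\Gamma_i)/v(\Gamma_i)\ge c_\varrho$.*

**Theorem 1.3.** *Let $G(\mathbb Z)$ be $\mathrm{SL}(3,\mathbb Z)$, or $\mathrm{SL}(2,\mathcal O_F)$ with $F$ imaginary quadratic. Let $\Lambda$ be a strongly acyclic $G(\mathbb Z)$-lattice. If $\nu(N_i)\to\infty$, then (1.1) holds for $\Gamma(N_i)$ in every degree. In every tower $N_1\mid N_2\mid\cdots$ with $N_i\to\infty$, we have $\liminf h^{q_0}(\Gamma(N_i))/v(\Gamma(N_i))>0$.*

For example, the congruence subgroups of $\mathrm{SL}(3,\mathbb Z)$ satisfy $\log|H^3(\Gamma(i!);\mathbb Z^3)_{\rm tor}|\sim c_\varrho\, v(\Gamma(i!))$.

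**Remark 1.4.** As in [BV], we attach $t^{(2)}$ to the bundle with fiber $\Lambda\otimes\mathbb R$. The formulas of [MR2] and [Be] carry an extra factor $2$, which comes from counting the lattice as a full lattice in the complex fiber.

**Remark 1.5.** We do not prove the full conjecture (1.1). In the presence of Eisenstein cohomology, we do not obtain the exact limit for levels such as $p^k$. In Theorem 1.2 with $r_1\ge2$, we do not show that all degrees $q\ne q_0$ are negligible. Strong acyclicity is used throughout. For vanishing results in low degrees with trivial coefficients, see [ABFG] and [Sl].

The proof uses compact truncations $W$ of $\Gamma'\backslash\widetilde X$, as Lück and Schick [LS] did for the $L^2$-torsion of hyperbolic manifolds. The main observation is that the spectral gap on the complete manifold makes the de Rham complex of $W$ a bounded homotopy retract of that of a thin shell near $\partial W$. The shell has an integral model with few cells. The spectral comparison of Gromov and Shubin [GS] and the integrality argument of Lück [Lü] then control all small eigenvalues.

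That the boundary has a small integral model is also a key point in [ABFG]. Regulators are estimated with the deck group, an idea used for abelian covers in [BV, §7], [Ra2] and [Lê].

The paper is organized as follows. In §2 we construct the truncations, and in §3 we estimate their small eigenvalues. In §4 we determine the asymptotics of their analytic torsion. The regulators are bounded in §5. Theorem 1.1 is proved in §6, and Theorems 1.2 and 1.3 in §7.

## 2. Geometry of the truncations

From now on $G$ is $\mathbb Q$-isotropic and $\Lambda$ is strongly acyclic. The letters $C$ and $a$ denote large and small positive constants depending only on the fixed data. Let $x_0=K\in\widetilde X$. The following function is a variant of the exhaustion functions of Raghunathan [Rag] and Leuzinger [Leu].

**Lemma 2.1.** *There are a smooth $\Gamma$-invariant function $\beta$ on $\widetilde X$ and constants $T_0\ge1$, $a_1>0$ such that:*

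1. *$|\nabla\beta|\le1$, all higher derivatives of $\beta$ are bounded, and $|\nabla\beta|\ge a$ where $\beta\ge T_0$;*
2. *if $T\ge T_0$ and $\beta(x)\le T$, then $\operatorname{dist}(x,\Gamma x_0)\le CT$;*
3. *$\operatorname{vol}(\Gamma\backslash\{\beta\ge T\})\le Ce^{-a_1T}$.*

*Proof.* Fix a minimal rational parabolic subgroup and a maximal split torus in it. Let $\alpha_j$ be the simple roots and $\mathfrak a^+$ the closed positive chamber. By reduction theory [Bo], $G_\infty=\Gamma\,\Xi\,\mathfrak S$ with $\Xi\subset G(\mathbb Q)$ finite and $\mathfrak S$ a Siegel set. Each element of $\mathfrak S$ has the form $e^Hu$ with $H\in\mathfrak a^+$ and $u$ in a fixed compact set. The part of $\mathfrak S$ where $|H|\ge s$ has volume $O(e^{-as})$.

Let $\mathfrak u_j$ be the nilradical of the maximal parabolic subgroup attached to $\alpha_j$. Let $w_j$ be a rational vector spanning $(\det\mathfrak u_j)^{\otimes k}\subset(\bigwedge^*\mathfrak g)^{\otimes k}$. Its weight $\chi_j$ is a positive multiple of a fundamental weight. In the representation $V_j$ generated by $w_j$, the $\chi_j$-weight space is a line and all other weights are $\le\chi_j-\alpha_j$.

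Distinct simple roots have nonpositive inner product. Hence, for $k$ large, each $\chi_j-\alpha_j$ is a nonnegative combination of the $\chi_l$. Define $H_0$ by $\alpha_j(H_0)=1$ for all $j$, and put $\ell_j=\chi_j(H_0)$. The function $\|H\|_*=\max_j\chi_j(H)/\ell_j$ is comparable to $|H|$ on $\mathfrak a^+$, and
$$(\chi_j-\alpha_j)(H)\le(\ell_j-1)\|H\|_* .\tag{2.1}$$

Choose $K$-invariant norms on the $V_j\otimes\mathbb R$. For $w\in\Gamma\Xi w_j$, put $b_w(gK)=-\ell_j^{-1}\log\|g^{-1}w\|$. Let $b$ be the maximum of all the $b_w$, for all $j$. It is $\Gamma$-invariant and Lipschitz.

Consider $x=\gamma\xi e^HuK$ with $\gamma\in\Gamma$ and $\xi\in\Xi$. The vectors $w'=(\gamma\xi)^{-1}w$ lie in a fixed lattice of $V_j$. If $w'$ is a multiple of $w_j$, then $b_w(x)\le\chi_j(H)/\ell_j+C$, with equality up to $O(1)$ for $w'=w_j$. Otherwise $w'$ has a component of norm $\ge a$ in a lower weight space, and (2.1) gives $b_w(x)\le(1-a)\|H\|_*+C$. Therefore $b(x)=\|H\|_*+O(1)$.

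If $b(x)$ is large, then only vectors of the first kind can realize the maximum on the ball $B(x,2)$. Hence $g_s=\gamma\xi e^{sH_0}(\gamma\xi)^{-1}$ satisfies $b(g_sy)=b(y)+s$ for $y\in B(x,1)$ and $s$ small. The Killing field of $g_s$ has bounded length at $x$.

Now convolve $b$ with a smooth radial probability density supported in the unit ball. The result has bounded derivatives, differs from $b$ by $O(1)$, and increases at unit rate along $g_sx$. A small multiple of it has all the required properties. ∎

In §6 we will need a finite twist of the coefficients. Fix a finite group $A$ and a $\mathbb Z[A]$-lattice $M$ with an invariant inner product. The main case is $M=\mathbb Z$. Let $\Gamma'\subset\Gamma$ be torsion free of finite index and equipped with a homomorphism to $A$. Put $X=\Gamma'\backslash\widetilde X$ and $v=v(\Gamma')$.

Let $L$ be the local system $\Lambda\otimes M$ on $X$. Give $E=L\otimes\mathbb R$ the metric coming from an admissible inner product on $V_{\mathbb R}$, normalized so that $L$ has covolume one. By the Casimir estimate of [BV, Lemma 4.1], which holds for every unitary representation of $G_\infty$, there is $0<\lambda_0\le1$, independent of $\Gamma'$, such that
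$$\Delta\ge\lambda_0\quad\text{on the }L^2\text{-forms of }(X,E).\tag{2.2}$$
The same bound holds on $\widetilde X$.

For $T\ge T_0+10$, put $\widetilde X_T=\{\beta\le T\}$ and $W=\Gamma'\backslash\widetilde X_T$. The flow of $\nabla\beta/|\nabla\beta|^2$ shows that $W$ is a compact deformation retract of $X$. It also identifies $\{T-1\le\beta\le T\}$ with $[T-1,T]\times\partial\widetilde X_T$.

On this collar we interpolate, with a fixed cutoff, to a product Riemannian metric near the boundary. We trivialize $E$ along the flow and reparametrize its metric so that it is constant in $\beta$ near the boundary. The lattice $L$ still has covolume one. The new metrics are uniformly equivalent to the old ones. By Lemma 2.1(1), the double of $\widetilde X_T$ and its flat bundle have bounded geometry, uniformly in $T$. On $W$ we always use these metrics and absolute boundary conditions.

Let $\operatorname{inj}(x)$ be the injectivity radius of $X$ at $x$.

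**Lemma 2.2.** *On $W$ we have $\operatorname{inj}\ge e^{-CT}$. If $\Gamma'=\Gamma(N)$, then $\operatorname{inj}\ge a\log N-CT$ on $W$.*

*Proof.* By Lemma 2.1(2), at most $e^{CT}$ elements of $\Gamma$ move a point of $\widetilde X_T$ by at most $1$. If an element of infinite order moves the point by $\varepsilon$, its first $\lfloor1/\varepsilon\rfloor$ powers are among them. This gives the first claim.

A nontrivial element of $\Gamma(N)$ has an entry of size at least $N-1$, so it moves $x_0$ by at least $a\log N-C$. The second claim follows from normality and Lemma 2.1(2). ∎

Our errors will be measured by
$$\kappa=e^{-a_1T}v+e^{C_1T}\operatorname{vol}\{x\in W:\operatorname{inj}(x)\le2\},$$
where $C_1$ is a sufficiently large fixed constant.

We call $(\Gamma_i)$ a *Farber sequence* if, for every $\gamma\in\Gamma$ of infinite order, the proportion of points of $\Gamma/\Gamma_i$ fixed by $\gamma$ tends to $0$. Since $\Gamma\backslash\widetilde X_T$ is compact, it follows for fixed $T$ and $r$ that $\operatorname{vol}\{x\in W_i:\operatorname{inj}(x)\le r\}=o(v_i)$. In particular,
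$$\limsup_{i\to\infty}\kappa_i/v_i\le e^{-a_1T}.\tag{2.3}$$
The groups $\Gamma(N)$ form a Farber sequence.

We use three standard facts about the heat kernel on forms on complete manifolds of bounded geometry; see [CGT] and [LS]. For $0<t\le t_0$, with constants depending only on $t_0$ and the geometric bounds:

- **(H1)** The kernel is bounded by $Ct^{-n/2}e^{-\operatorname{dist}(x,y)^2/Ct}$.
- **(H2)** Its asymptotic expansion on the diagonal as $t\to0$ is uniform.
- **(H3)** If two geometries agree on $B(x,r)$ with $r\ge a$, their kernels differ on $B(x,r/4)\times B(x,r/4)$ by at most $Ce^{-r^2/Ct}$.

The absolute heat kernel of $\widetilde X_T$ is the kernel of the double plus its reflection. That of $W$ is obtained by summing over $\Gamma'$. By (H1) and Lemma 2.2, $\operatorname{tr}e^{-\Delta}(x,x)$ is at most $C$ where $\operatorname{inj}\ge2$, and at most $e^{CT}$ elsewhere. Therefore
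$$\operatorname{Tr}e^{-\Delta}\le C(v+\kappa),\qquad\int_{\{T-2\le\beta\le T\}}\operatorname{tr}e^{-\Delta}(x,x)\,dx\le C\kappa .\tag{2.4}$$

## 3. Small eigenvalues

Let $R^q$ be the covolume of $H^q(W;L)_{\rm free}$ for the $L^2$-metric on harmonic forms. The goal of this section is the following result, whose constants are independent of $\Gamma'$ and $T$.

**Proposition 3.1.**

1. *The restriction map $H^*(W;E)\to H^*(\partial W;E)$ is injective.*
2. *The Laplacian of $W$ has at most $C\kappa$ eigenvalues in $[0,\lambda_0/4]$.*
3. *Its eigenvalues satisfy $\sum_{0<\lambda\le\lambda_0/4}|\log\lambda|\le CT\kappa$.*
4. *$\log R^q\ge-CT\kappa$.*
5. *$\log|H^q(\partial W;L)_{\rm tor}|\le CT\kappa$.*

Consider the shells $Z=\{T-2\le\beta\le T\}$ and $Z'=\{T-5\le\beta\le T-3\}$ in $W$. Let $\chi$ be a cutoff function with $|d\chi|\le C$, equal to $1$ on $W\setminus Z$ and supported in $\{\beta<T-1\}$. Write $\mathcal D(\cdot)$ for the complex of $E$-valued $L^2$-forms whose differential is in $L^2$.

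**Lemma 3.2.** *There are a cochain map $\Psi:\mathcal D(Z')\to\mathcal D(W)$ and an operator $H'$ on $\mathcal D(W)$, both of $L^2$-norm at most $C$, such that*
$$\omega=\Psi(\omega|_{Z'})+dH'\omega+H'd\omega .$$

*Proof.* By (2.2), the operator $\mathcal B=d^*\Delta^{-1}$ on $X$ is bounded, and $d\mathcal B+\mathcal Bd=\mathrm{Id}$ on $\mathcal D(X)$. Apply this identity to $\chi\omega$ and restrict to $W$. We get
$$\omega=\Phi(\omega|_Z)+d\mathcal B(\chi\omega)+\mathcal B(\chi\,d\omega),\qquad\Phi(\alpha)=(1-\chi)\alpha+\mathcal B(d\chi\wedge\alpha).$$
The same identity, applied to $d\chi\wedge\alpha$, shows that $\Phi:\mathcal D(Z)\to\mathcal D(W)$ commutes with $d$.

The flow of $-\nabla\beta/|\nabla\beta|^2$ for time $3$ is a map $\varphi:Z\to Z'$. Integration along the flow gives a uniformly bounded chain homotopy between $\omega|_Z$ and $\varphi^*(\omega|_{Z'})$. Take $\Psi=\Phi\varphi^*$. ∎

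Let $\mathcal E\subset\mathcal D(W)$ be the finite dimensional subcomplex spanned by the eigenforms with eigenvalue at most $1$. The orthogonal projection $\Pi$ onto $\mathcal E$ commutes with $d$.

**Lemma 3.3.** *There is a complex $\mathcal C$ of based free abelian groups, of total rank at most $C\kappa$, with $\|d_{\mathcal C}\|\le e^{CT}$. There are cochain maps $I:\mathcal E\to\mathcal C_{\mathbb R}$ and $J:\mathcal C_{\mathbb R}\to\mathcal E$ and an operator $H$ on $\mathcal E$, all of norm at most $e^{CT}$, such that*
$$\mathrm{Id}-JI=dH+Hd .\tag{3.1}$$
*Moreover, $I$ sends integral classes to integral classes, and $H^*(\partial W;L)$ is a direct summand of $H^*(\mathcal C)$.*

*Proof.* Put $\rho=\frac1{100}\min(1,\operatorname{inj})$. This is a $\frac1{100}$-Lipschitz function, and $\rho\ge e^{-CT}$ on $W$. Choose a maximal set of points $x_j\in Z'$ such that the balls $B(x_j,\rho_j/10)$ are disjoint, where $\rho_j=\rho(x_j)$. Then the balls $B(x_j,\rho_j/2)$ cover $Z'$. The balls $B(x_j,20\rho_j)$ are embedded, lie where the metrics were not modified, and each meets boundedly many others.

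Let $\mathcal N$ be the nerve of the balls $B(x_j,\rho_j)$. It has bounded degree. By Lemma 2.1(3), at most $Ce^{-a_1T}v$ vertices have $\rho_j=1/100$. At most $e^{CT}\operatorname{vol}\{x\in W:\operatorname{inj}\le2\}$ vertices have smaller $\rho_j$. So $\mathcal N$ has at most $C\kappa$ simplices.

A subordinate partition of unity gives a map $p:Z'\to|\mathcal N|$ with derivative at most $e^{CT}$. Riemannian barycenters give a map
$$f:|\mathcal N|\to\{T-6\le\beta\le T-2\},$$
which is smooth with bounded derivative on each simplex, since the curvature is nonpositive. Short geodesics join $fp$ to the inclusion of $Z'$. That inclusion is a homotopy equivalence, and $Z'\simeq\partial W$. Hence $H^*(\partial W;L)$ is a direct summand of the cohomology of $\mathcal C=C^*(\mathcal N;f^*L)$.

To choose a basis of $\mathcal C$, fix bases of $\Lambda$ and $M$. For each simplex, lift a vertex to a point within distance $CT$ of some $\gamma x_0$ with $\gamma\in\Gamma$, and translate the basis of $\Lambda$ by $\varrho(\gamma)$. The resulting norm agrees with the bundle metric up to a factor $e^{CT}$. Thus $\|d_{\mathcal C}\|\le e^{CT}$.

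Let $I\omega$ be the cochain obtained by integrating $f^*\omega$. Let $J'c$ be the pull-back by $p$ of the Whitney form of $c$. On simplicial forms, Dupont [Du] gives a chain homotopy between the identity and integration followed by the Whitney map. It is built simplex by simplex from cone operators and Whitney forms, so it is bounded in the supremum norm. Combining it with the geodesic homotopy gives
$$\omega|_{Z'}=J'I\omega+dH''\omega+H''d\omega,$$
where $|H''\omega|\le e^{CT}\sup_{B(x_j,10\rho_j)}|\omega|$ on $Z'\cap B(x_j,\rho_j)$.

Interior elliptic estimates give
$$\sup_{B(x_j,10\rho_j)}|\omega|^2\le C\rho_j^{-n}\sum_{k=0}^n\|\Delta^k\omega\|^2_{L^2(B(x_j,20\rho_j))}.$$
For $\omega\in\mathcal E$ we have $\|\Delta^k\omega\|\le\|\omega\|$. Summing over $j$, we see that $I$ and $H''$ have norm at most $e^{CT}$ on $\mathcal E$. Also $\|J'\|\le e^{CT}$. Now take $J=\Pi\Psi J'$ and $H=\Pi(H'+\Psi H'')$. On cohomology $I$ equals $f^*$, so it preserves integrality. ∎

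*Proof of Proposition 3.1.* Part (1) follows from Lemma 3.2.

For (2), let $\omega$ be an eigenform with eigenvalue at most $\lambda_0/4$. Applying (2.2) to $\chi\omega$ gives
$$\sqrt{\lambda_0}\,\|\chi\omega\|\le\|(d+d^*)(\chi\omega)\|\le\tfrac12\sqrt{\lambda_0}\,\|\omega\|+C\|\omega\|_{L^2(Z)} .$$
Hence $\|\omega\|\le C\|\omega\|_{L^2(Z)}$. Sum the squares over an orthonormal family of such eigenforms and use (2.4).

For (3), let $D=e^{CT}$ bound all the norms in Lemma 3.3. The nonzero eigenvalues of $\Delta$ are the squares of the nonzero singular values of $d$. Fix a degree, and let $s_1\le s_2\le\cdots$ be these singular values in that degree. Let $\sigma_1\le\sigma_2\le\cdots$ be those of $d_{\mathcal C}$. By (2), the $s_k\in[1/2D,\sqrt{\lambda_0}/2]$ contribute at most $CT\kappa$.

Suppose $s_k<1/2D$, and let $\omega$ lie in the span of the first $k$ coexact eigenforms. Let $\bar I\omega$ be the component of $I\omega$ orthogonal to $\ker d_{\mathcal C}$. The map $J$ sends cocycles to closed forms, and these are orthogonal to $\omega$. So (3.1) gives
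$$\|\omega\|^2=\langle J\bar I\omega,\omega\rangle+\langle Hd\omega,\omega\rangle\le D\|\bar I\omega\|\|\omega\|+\tfrac12\|\omega\|^2 .$$
Thus $\|\bar I\omega\|\ge\|\omega\|/2D$, while $\|d_{\mathcal C}\bar I\omega\|=\|Id\omega\|\le Ds_k\|\omega\|$. The min-max principle yields $\sigma_k\le2D^2s_k$.

Since $d_{\mathcal C}$ is an integer matrix, $\prod_k\sigma_k^2$ is a positive integer. Therefore
$$\sum_k\log^+(1/\sigma_k)\le\sum_k\log^+\sigma_k\le\operatorname{rank}\mathcal C\cdot\log D\le CT\kappa .$$
This proves (3).

For (4), let $b=\dim H^q(W;E)$, so that $b\le C\kappa$. By (3.1), $I$ is injective on cohomology. Represent the images of a basis of $H^q(W;L)_{\rm free}$ by integral cocycles $z_1,\dots,z_b$. Their projections orthogonal to $\operatorname{Im}d_{\mathcal C}$ span a parallelepiped of volume at most $D^bR^q$.

Choose columns $y_1,\dots,y_r$ of $d_{\mathcal C}$ forming a basis of $\operatorname{Im}d_{\mathcal C}$ in degree $q$. The $z_j$ and $y_j$ are linearly independent integer vectors, so together they span a volume of at least $1$. Hence $1\le D^{b+r}R^q$, which proves (4).

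Finally, the torsion of the cokernel of an integer matrix has order dividing each nonzero minor of maximal size. Hadamard's inequality gives $|H^q(\mathcal C)_{\rm tor}|\le D^{\operatorname{rank}\mathcal C}$, and (5) follows. ∎

Taking $T=\varepsilon\log N$ with $\varepsilon$ small, Lemma 2.2 and part (2) give
$$b_q(N):=\dim H^q(\Gamma(N);V)\le CN^{-a}\,v(\Gamma(N)).\tag{3.2}$$

## 4. Analytic torsion of the truncations

Define the analytic torsion of $(W,E)$ by $\log\mathcal T(W)=\frac12\sum_q(-1)^qq\,\zeta_q'(0)$.

**Proposition 4.1.** *Let $(\Gamma_i)$ be a Farber sequence of torsion free subgroups, each with a homomorphism to $A$. Then*
$$\lim_{T\to\infty}\limsup_{i\to\infty}\left|\frac{\log\mathcal T(W_i)}{v_i}-\operatorname{rank}(M)\,t^{(2)}_{\widetilde X}(\varrho)\right|=0 .$$

*Proof.* Let $\theta_i(t)=\sum_q(-1)^qq\operatorname{Tr}e^{-t\Delta_q}$ on $W_i$. Let $\widetilde\theta(t)$ be the corresponding pointwise trace on $\widetilde X$, with coefficients $V_{\mathbb R}\otimes M$. For $t_0\ge2$, put
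$$S(f)=\frac12\frac{d}{ds}\Big|_{s=0}\frac1{\Gamma(s)}\int_0^{t_0}t^{s-1}f(t)\,dt .$$
Then
$$\log\mathcal T(W_i)=S(\theta_i)-\theta_i(\infty)S(1)+\frac12\int_{t_0}^\infty\bigl(\theta_i(t)-\theta_i(\infty)\bigr)\frac{dt}t .$$

An eigenvalue $0<\lambda\le\lambda_0/4$ contributes at most $C(1+|\log\lambda|)$ to the last integral. A larger one contributes at most $Ce^{-\lambda_0t_0/4}e^{-\lambda}$. By Proposition 3.1 and (2.4), the last two terms are therefore bounded by
$$C_{t_0}T\kappa_i+Ce^{-\lambda_0t_0/4}(v_i+\kappa_i).\tag{4.1}$$

Next write the heat kernel of $W_i$ as a sum over $\Gamma_i$. For fixed $T$ and $t_0$, (H1) and Lemma 2.2 bound the terms with $\gamma\ne1$ by $C_{T,t_0}\exp(-\operatorname{inj}(x)^2/C_{T,t_0}t)$ in total. By the Farber property, they contribute $o(v_i)$ to $S(\theta_i)$.

The term $\gamma=1$, divided by $v_i$, is independent of $i$. We claim that it tends to $S(\widetilde\theta)$ as $T\to\infty$. On $\{\beta\le T/2\}$ this follows from (H3). The remaining region has relative volume $O(e^{-a_1T/2})$. There the kernel of the double contributes a bounded amount per unit volume, by (H1) and (H2).

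The reflected kernel contributes a bounded amount per unit volume outside the product collar, by (H1). In the collar, its integral in the normal direction is a combination of the pointwise heat traces of $\partial\widetilde X_T$ with coefficients $\pm\frac14$, up to $O(e^{-a/t})$, by (H3). By (H2), this contributes a bounded amount per unit area, and $\Gamma\backslash\partial\widetilde X_T$ has area $O(e^{-a_1T})$. This proves the claim.

By the gap on $\widetilde X$, $S(\widetilde\theta)$ tends to $\operatorname{rank}(M)\,t^{(2)}_{\widetilde X}(\varrho)$ as $t_0\to\infty$. Now use (4.1) and (2.3), and let $i$, $T$ and $t_0$ tend to infinity in this order. ∎

We apply the Cheeger–Müller theorem for manifolds with boundary, due to Brüning and Ma [BM]. Suppose that the metric on $\det E$ is flat and that the metrics are products near the boundary. The theorem then says that the logarithms of the analytic and Reidemeister torsions differ by a universal multiple of $\operatorname{rank}(E)\chi(\partial W)$.

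Here $\chi(\partial W)=2\chi(W)=O(\kappa)$ by Proposition 3.1(2). Expressing the Reidemeister torsion through integral cohomology as in [BV, §2], we obtain
$$\log\mathcal T(W)=\sum_q(-1)^q\bigl(\log R^q-\log|H^q(W;L)_{\rm tor}|\bigr)+O(\kappa).\tag{4.2}$$
If $H^*(W;E)=0$, all regulators equal $1$. This yields the following.

**Theorem 4.2.** *In the setting of Proposition 4.1, suppose that $H^*(\Gamma_i;V\otimes M)=0$ for all $i$. Then*
$$\lim_{i\to\infty}\frac1{v_i}\sum_q(-1)^{q-q_0}\log|H^q(\Gamma_i;\Lambda\otimes M)|=\operatorname{rank}(M)\,c_\varrho .$$

## 5. Regulators

Let $\Gamma'\subset\Gamma$ have finite index, and let $\sigma$ be a representation of $\Gamma'$ in characteristic zero with finite image. We call $\sigma$ *cuspidal* if $\sigma^{\Gamma'\cap U}=0$ for the unipotent radical $U$ of every proper rational parabolic subgroup.

**Lemma 5.1.** *If $H^*(\Gamma'\cap P;V\otimes\sigma)=0$ for every proper rational parabolic subgroup $P$, then $H^*(\Gamma';V\otimes\sigma)=0$. The hypothesis holds if $\sigma$ is cuspidal.*

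*Proof.* Choose a torsion free normal subgroup $\Gamma''$ of finite index in $\Gamma'$, contained in $\ker\sigma$. By Proposition 3.1(1), the compactly supported cohomology of $\Gamma''\backslash\widetilde X$ maps to zero in $H^*(\Gamma'';V)$. So $H^*(\Gamma'';V)$ injects into the cohomology of the Borel–Serre boundary.

Tensor with $\sigma$ and take $\Gamma'/\Gamma''$-invariants. The target is then the limit of a spectral sequence whose first page consists of the groups $H^*(\Gamma'\cap P;V\otimes\sigma)$; see [BS]. This proves the first claim.

By Nomizu's theorem, $\Gamma'\cap U$ acts trivially on $H^*(\Gamma''\cap U;\mathbb Q)$. Hence $H^*(\Gamma'\cap U;\sigma)=0$ if $\sigma$ is cuspidal. Since $V$ has a filtration with trivial $U$-quotients, $H^*(\Gamma'\cap U;V\otimes\sigma)=0$ as well. The Hochschild–Serre spectral sequence gives the second claim. ∎

For the rest of this section, let $\Gamma=G(\mathbb Z)$, $M=\mathbb Z$ and $Q=\Gamma/\Gamma(N)$. Give each irreducible complex representation $\sigma$ of $Q$ its Plancherel mass $(\dim\sigma)^2/|Q|$. Let $\mu(N)$ be the total mass of those that are not cuspidal.

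**Lemma 5.2.** *There is $0<\eta<1$ such that $\mu(N)\le C\eta^{\nu(N)}$.*

*Proof.* Let $p$ be large, so that $G$ is a semisimple group scheme over $\mathbb Z_p$, and suppose that $p^k$ exactly divides $N$. By strong approximation, $G(\mathbb Z/p^k)$ is a direct factor of $Q$. Each rational parabolic subgroup extends over $\mathbb Z_p$, and the image of $\Gamma\cap U$ in $Q$ contains $U(\mathbb Z/p^k)$.

Call a representation of $G(\mathbb Z/p^k)$ *good* if it has no nonzero vector fixed by $U(\mathbb Z/p^k)$, for any proper parabolic subgroup over $\mathbb Z_p$. A representation of $Q$ with a good factor is cuspidal, and Plancherel mass is multiplicative. It therefore suffices to show that the good representations have mass at least $1/w-O(1/p)$, uniformly in $k$, where $w$ is the order of the absolute Weyl group.

Let $\mathsf T$ be an anisotropic maximal torus of $G$ over $\mathbb F_p$, of dimension $r$. It lies in no proper parabolic subgroup over $\mathbb F_p$.

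Suppose $k=1$. By Deligne and Lusztig [DL], each character of $\mathsf T(\mathbb F_p)$ in general position gives an irreducible cuspidal representation of dimension $|G(\mathbb F_p)|_{p'}/|\mathsf T(\mathbb F_p)|$. At most $w$ characters give the same representation. All but $O(p^{r-1})$ characters are in general position, since a nontrivial Weyl element fixes a subgroup of smaller dimension with boundedly many components. The mass of these representations is at least
$$\frac{1-O(1/p)}{w}\cdot\frac{|G(\mathbb F_p)|_{p'}^2}{|\mathsf T(\mathbb F_p)|\,|G(\mathbb F_p)|}=\frac1w-O(1/p).$$

Suppose $k\ge2$. The kernel of reduction modulo $p^{k-1}$ is $\mathfrak g(\mathbb F_p)$. We identify its characters with $\mathfrak g(\mathbb F_p)$ by the Killing form. An irreducible representation restricts to a sum of characters in a single adjoint orbit. Restricting the regular representation shows that the representations lying over an orbit $\mathcal O$ have mass $|\mathcal O|/|\mathfrak g(\mathbb F_p)|$.

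If there is a $U$-fixed vector, the orbit meets $\mathfrak u^\perp=\operatorname{Lie}P$. This is impossible for the orbit of a regular element of $\operatorname{Lie}\mathsf T$, because $P$ would then contain its connected centralizer, a conjugate of $\mathsf T$. The torus has at least $|G(\mathbb F_p)|/(w|\mathsf T(\mathbb F_p)|)$ conjugates, each with $p^r(1-O(1/p))$ regular elements in its Lie algebra. These orbits therefore have mass at least $1/w-O(1/p)$. ∎

**Proposition 5.3.** *For fixed $T$, the regulators of $W=\Gamma(N)\backslash\widetilde X_T$ satisfy*
$$\log R^q\le\bigl(C\mu(N)+o(1)\bigr)\,v(\Gamma(N))\qquad(N\to\infty),$$
*with $C$ independent of $T$.*

*Proof.* Fix a resolution $F_*$ of $\mathbb Z$ by finitely generated free $\mathbb Z[\Gamma]$-modules, which exists by [BS]. Then
$$\mathcal F^q=\operatorname{Hom}_{\Gamma(N)}(F_q,\Lambda)\cong(\Lambda\otimes\mathbb Z[Q])^{r_q}$$
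has a natural basis, which we declare orthonormal. The differentials are integer matrices of bounded norm, and they commute with the orthogonal action of $Q$. Let $\Delta_{\mathcal F}$ be the Laplacian in degree $q$. Put $\mathcal H=\mathcal F^q\cap\ker\Delta_{\mathcal F}$ and $b=b_q(N)$.

We first compare with the analytic metric. Choose a partition of unity $(\phi_\gamma)_{\gamma\in\Gamma}$ on $\widetilde X_T$ consisting of the translates of one compactly supported function. Choose a $\Gamma$-equivariant chain map $\iota$ from the homogeneous bar resolution to $F_*$. A cocycle $c$ is represented by the closed form
$$\sum c(\iota(\gamma_0,\dots,\gamma_q))\,\phi_{\gamma_0}\,d\phi_{\gamma_1}\wedge\dots\wedge d\phi_{\gamma_q}.$$
Only finitely many $\Gamma$-orbits of tuples occur, so this form has $L^2$-norm at most $C_T\|c\|$. Since $\mathcal H$ maps onto a finite index subgroup of $H^q(W;L)_{\rm free}$, we get
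$$R^q\le C_T^{\,b}\operatorname{covol}(\mathcal H).$$

Let $\operatorname{pr}$ be the orthogonal projection onto $\mathcal H_{\mathbb R}$. As $\mathcal H$ is primitive in a unimodular lattice, its dual is $\operatorname{pr}\mathcal F^q$. Hence $\operatorname{covol}(\mathcal H)^2=[\operatorname{pr}\mathcal F^q:\mathcal H]$.

Let $e$ be the sum of the central idempotents of the non-cuspidal representations of $Q$. This set of representations is stable under Galois conjugation and duality, so $e$ is self-adjoint and $|Q|e\in\mathbb Z[Q]$. Put $\mathcal G=\mathcal F^q\cap e\mathcal F^q_{\mathbb Q}$. Its rank is at most $C\mu(N)|Q|$.

By Lemma 5.1, $\mathcal H\subset\mathcal G$. Hence $|Q|\operatorname{pr}\mathcal F^q\subset\operatorname{pr}\mathcal G$, and so
$$[\operatorname{pr}\mathcal F^q:\operatorname{pr}\mathcal G]\le|Q|^b .$$
With $\mathcal G'=\mathcal G\cap\mathcal H^\perp$, we have $\operatorname{pr}\mathcal G/\mathcal H\cong\mathcal G/(\mathcal H\oplus\mathcal G')$. The Laplacian embeds this group into $\mathcal G'/\Delta_{\mathcal F}\mathcal G'$, whose order is $\det(\Delta_{\mathcal F}|_{\mathcal G'})\le C^{\operatorname{rank}\mathcal G}$. Altogether,
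$$\log R^q\le b\log C_T+\tfrac12 b\log|Q|+C\mu(N)|Q| .$$
Since $|Q|\le N^C$ and $|Q|$ is proportional to $v(\Gamma(N))$, the first two terms are negligible by (3.2). ∎

## 6. Exponential growth of torsion in cohomology

*Proof of Theorem 1.1(1).* Proposition 3.1(4), Lemma 5.2 and Proposition 5.3 give
$$\limsup_{N\to\infty,\ \nu(N)\ge k}\frac{|\log R^q|}{v(\Gamma(N))}\le CTe^{-a_1T}+C\eta^k .$$
Insert this into (4.2), apply Proposition 4.1, and let $T\to\infty$. ∎

For a tower with boundedly many primes, we twist by a cuspidal character of bounded order.

**Lemma 6.1.** *For every prime $p$ there is $j\ge1$ with the following property. If $p^{j+1}\mid N'$, there is a homomorphism*
$$\psi:\Gamma(N')/\Gamma(p^jN')\to\mathbb Z/p^j$$
*that is nontrivial on $\Gamma(N')\cap U$ for the unipotent radical $U$ of every proper rational parabolic subgroup.*

*Proof.* The semisimple group $G$ has an anisotropic maximal torus over $\mathbb Q_p$ [PR, Theorem 6.21]. A regular element $Y$ of its Lie algebra lies in no proper parabolic subalgebra over $\mathbb Q_p$. So the Killing pairing with $Y$ vanishes on none of their nilradicals $\mathfrak u$. Extend a nonzero multiple of this pairing to a linear form $\xi:M_m(\mathbb Z_p)\to\mathbb Z_p$. The flag varieties over $\mathbb Q_p$ are compact, so there is $j$ such that $\xi$ is nonzero modulo $p^j$ on every $\mathfrak u\cap M_m(\mathbb Z_p)$.

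Let $p^k$ exactly divide $N'$, with $k>j$, and define
$$\psi(\gamma)=\xi\bigl(p^{-k}(\gamma-1)\bigr)\bmod p^j .$$
This is a homomorphism, and it is trivial on $\Gamma(p^jN')$. For $Y'\in\mathfrak u\cap M_m(\mathbb Z_p)$, the same formula takes the value $\xi(Y')$ on $\exp(p^kY')$. By strong approximation for $U$, this element is a $p$-adic limit of elements of $\Gamma(N')\cap U$. ∎

*Proof of Theorem 1.1(2).* If $\nu(N_i)$ is unbounded, it tends to infinity and part (1) applies. Otherwise there is a prime $p$ whose exponent in $N_i$ tends to infinity. Take $j$ as in Lemma 6.1. For large $i$, put $N_i'=N_i/p^j$, and let $\Gamma(N_i')$ act on $M=\mathbb Z[e^{2\pi\sqrt{-1}/p^j}]$ through $\psi$.

The representation $M_{\mathbb Q}$ is cuspidal. By Lemma 5.1 and Theorem 4.2, the groups $H^q(\Gamma(N_i');\Lambda\otimes M)$ are finite and
$$\liminf_{i\to\infty}\frac1{v(\Gamma(N_i'))}\sum_q\log|H^q(\Gamma(N_i');\Lambda\otimes M)|\ge c_\varrho .\tag{6.1}$$

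The group $A_i=\Gamma(N_i')/\Gamma(N_i)$ has order at most $p^{jm^2}$. Consider the Hochschild–Serre spectral sequence
$$E_2^{s,q}=H^s\bigl(A_i;H^q(\Gamma(N_i);\Lambda)\otimes M\bigr)\Longrightarrow H^{s+q}(\Gamma(N_i');\Lambda\otimes M).$$
Its terms are finite. For $s=0$ this is because the limit vanishes rationally. Separate $H^q(\Gamma(N_i);\Lambda)$ into its torsion subgroup and free quotient. Since $|A_i|$ is bounded, the bar complex gives, for $s\le n$,
$$\log|E_2^{s,q}|\le C_p\bigl(h^q(\Gamma(N_i))+b_q(N_i)\bigr).$$
The Betti numbers are negligible by (3.2), and $v(\Gamma(N_i))\le p^{jm^2}v(\Gamma(N_i'))$. The result now follows from (6.1). ∎

## 7. The groups SL(2) and SL(3)

We first observe that the acyclicity hypothesis of [MR2] is automatic. The computation of the boundary cohomology goes back to Harder [Ha].

**Lemma 7.1.** *Let $G=\operatorname{Res}_{F/\mathbb Q}\mathrm{SL}(2)$, where $F$ has a real place, and let $\Lambda$ be strongly acyclic. For every torsion free $\Gamma'\subset\Gamma$ of finite index, $H^*(\partial W;E)=0$ and $H^*(\Gamma';V)=0$.*

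*Proof.* A constituent of $V_{\mathbb C}$ has the form $\tau=\bigotimes_{\sigma:F\to\mathbb C}\mathrm{Sym}^{d_\sigma}$. Composition with $\vartheta$ exchanges $d_\sigma$ and $d_{\bar\sigma}$.

For a rational Borel subgroup $P$, the group $\Gamma'\cap P$ is an extension of a finite index subgroup $\mathcal U\subset\mathcal O_F^*$ by a lattice in $F$. The cohomology of this lattice with coefficients in $\tau$ is a sum of characters
$$u\mapsto\prod_\sigma\sigma(u)^{a_\sigma},\qquad a_\sigma\in\{d_\sigma,-d_\sigma-2\},$$
of $\mathcal U$. A nontrivial character has no cohomology.

Suppose that one of these characters is trivial. Apply $s\in\operatorname{Aut}(\mathbb C)$ and take absolute values. By Dirichlet's unit theorem, $a_{s^{-1}\sigma}+a_{s^{-1}\bar\sigma}$ is independent of $\sigma$, so it equals twice the average of the $a_\sigma$. Taking $\sigma$ real and varying $s$ shows that all the $a_\sigma$ are equal. Then all the $d_\sigma$ are equal, so $\tau\cong\tau\circ\vartheta$, a contradiction.

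Thus the boundary cohomology vanishes, and Lemma 5.1 gives $H^*(\Gamma';V)=0$. ∎

Next we bound the low degrees. The use of the congruence subgroup property for this purpose was indicated in [BV, §1].

**Lemma 7.2.** *Let $G$ be $\mathrm{SL}(3)$ or $\operatorname{Res}_{F/\mathbb Q}\mathrm{SL}(2)$, and let $\Gamma(N)\subset\Gamma'\subset\Gamma$ with $N\ge2$. Then $h^1(\Gamma')\le C\log N$. If every finite index subgroup of $G(\mathbb Z)$ is a congruence subgroup and $H^1(G(\mathbb Z);V)=0$, then also $h^2(\Gamma')\le C(\log N)^2$.*

*Proof.* Put $B=V/\Lambda=\bigoplus_pB_p$. The group $H^q(\Gamma';\Lambda)_{\rm tor}$ is a quotient of $H^{q-1}(\Gamma';B)$, so we bound $H^0$ and $H^1$ of $B$.

We begin with a local estimate. Let $\mathcal K$ be the principal congruence subgroup of level $p^k$ in $G(\mathbb Z_p)$. We claim that there is $k_0$, independent of $p$, such that
$$|H^0(\mathcal K;B_p)|\le p^{Ck},\qquad|H^1_{\rm cont}(\mathcal K;B_p)|\le p^{Ck}\qquad(k\ge k_0).\tag{7.1}$$

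Let $Y_1,\dots,Y_r$ be a basis of $\mathfrak g\cap M_m(\mathbb Z)$, with structure constants $c_{ij}^l$. The uniform pro-$p$ group $\mathcal K$ is generated by the elements $x_i=\exp(p^kY_i)$. They act on $\Lambda\otimes\mathbb Z_p$ as $1+p^kY_i+O(p^{2k-C})$ and satisfy relations
$$[x_i,x_j]=\prod_lx_l^{a_{ij}^l},\qquad a_{ij}^l=p^kc_{ij}^l+O(p^{2k-C}).$$
A continuous cocycle is determined by its values on the $x_i$. The coboundaries are the image of a $p$-adic matrix $D_0$. The relations place the cocycles in the kernel of a matrix $D_1$ with $D_1D_0=0$. Expanding the relations gives
$$D_s=p^k\bigl(\partial_s+O(p^{k-C})\bigr),\qquad s=0,1,$$
where $\partial_s$ is the Chevalley–Eilenberg differential of $(\mathfrak g,V)$.

Since $V$ has no trivial constituent, $\partial_0$ is injective. By Whitehead's lemma, $\ker\partial_1=\operatorname{Im}\partial_0$. Fix nonzero minors of maximal size of $\partial_0$ and $\partial_1$. For $k\ge k_0$, the corresponding minors of $D_0$ and $D_1$ are nonzero and have valuation at most $Ck$. As $D_1D_0=0$, the ranks of $D_s$ and $\partial_s$ agree. The theory of elementary divisors now gives (7.1).

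For almost all $p$, the lattice $\Lambda\otimes\mathbb Z_p$ agrees with the completion of a fixed $G(\mathbb Z)$-invariant lattice, the group $G(\mathbb Z_p)$ is perfect, and $H^0(G(\mathbb Z_p);B_p)=0$. If $H^1(G(\mathbb Z);V)=0$, then also $H^1_{\rm cont}(G(\mathbb Z_p);B_p)=0$ for almost all $p$, because this group injects into $H^1(G(\mathbb Z);B_p)$. Let $N_0$ be the product of the exceptional primes, and replace $N$ by $(N_0N)^{k_0}$. Then (7.1) gives $|B^{\Gamma(N)}|\le N^C$, which proves the first claim.

Under the congruence subgroup property, $H^1(\Gamma(N);B)$ is the continuous cohomology of the closure $\prod_p\mathcal K_p$ of $\Gamma(N)$. The factors at primes other than $p$ are perfect or of order prime to $p$, so they have no nontrivial homomorphism to $B_p$. Inflation and restriction therefore embed $H^1(\Gamma(N);B)$ into $\bigoplus_{p\mid N}H^1_{\rm cont}(\mathcal K_p;B_p)$, which has order at most $N^C$.

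Finally, $\Gamma'/\Gamma(N)$ has order at most $N^C$, so it is generated by $C\log N$ elements. Hence
$$|H^1(\Gamma';B)|\le|B^{\Gamma(N)}|^{C\log N}\,|H^1(\Gamma(N);B)|\le e^{C(\log N)^2}.\qquad∎$$

*Proof of Theorem 1.2.* We use three known results.

- Since $F$ has a real place and infinitely many units, every finite index subgroup of $\mathrm{SL}(2,\mathcal O_F)$ is a congruence subgroup [Se].
- A congruence subgroup of index $s$ contains $\Gamma(N)$ for some $N\le Cs^C$ [LuS, §6.1].
- There are a finite index subgroup $\Gamma_0$ and $\varepsilon>0$ such that each $\gamma\in\Gamma_0\setminus\{1\}$ fixes $O_\gamma(s^{1-\varepsilon})$ cosets of any congruence subgroup of index $s$ in $\Gamma_0$ [ABB, Theorem 1.11].

Every element of infinite order has a nontrivial power in $\Gamma_0$, so the first and third results show that $(\Gamma_i)$ is a Farber sequence. Lemma 7.1 and Theorem 4.2 then give finiteness and (1.2).

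By Lemma 7.2, $h^1(\Gamma_i)$ and $h^2(\Gamma_i)$ are $o(v_i)$, both for $\Lambda$ and for its dual $\Lambda^*$, which is also strongly acyclic. Poincaré–Lefschetz duality and the universal coefficient theorem give
$$|H^q(W,\partial W;L)|=|H^{n+1-q}(W;L^*)| .$$
The exact sequence of the pair $(W,\partial W)$, Lemma 7.1 and Proposition 3.1(5) therefore show that
$$\log|H^q(\Gamma_i;\Lambda)|=\log|H^{n+1-q}(\Gamma_i;\Lambda^*)|+O(T\kappa_i).$$
Letting $i\to\infty$ and then $T\to\infty$, we find that $h^{n-1}(\Gamma_i)$ and $h^n(\Gamma_i)$ are $o(v_i)$ as well. Also $h^0=0$.

If $r_1=1$, then $n=5$ and only the degree $q_0=3$ remains, so (1.2) implies (1.1). If $r_1=2$, then $n=7$ and $q_0=4$ is the only remaining degree that enters (1.2) with a positive sign. ∎

*Proof of Theorem 1.3.* By [BS], the cohomological dimension of $\Gamma(N)$ for $N\ge3$ is $n-\operatorname{rank}_{\mathbb Q}G$. This is $3$ for $\mathrm{SL}(3,\mathbb Z)$ and $2$ for Bianchi groups, so it equals $q_0$ in both cases. Thus $h^q=0$ for $q>q_0$.

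The group $\mathrm{SL}(3,\mathbb Z)$ has the congruence subgroup property and satisfies $H^1(\mathrm{SL}(3,\mathbb Z);V)=0$ [BMS]. In both cases, Lemma 7.2 therefore gives $h^q(\Gamma(N))=O((\log N)^2)$ for $q<q_0$. The result follows from Theorem 1.1. ∎
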